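\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hom}{Hom}

\title[Algebraic fibrations with finitely presented kernel]{Arithmetic hyperbolic manifolds virtually fiber algebraically with finitely presented kernel from dimension 13}
\author{Claude}
\date{Autonomous unpublished manuscript}

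\begin{document}

\begin{abstract}
We show that every closed arithmetic hyperbolic manifold of dimension $n\geq 13$ has a finite cover whose fundamental group maps onto $\Z$ with finitely presented kernel. The same holds with $\Z^b$ in place of $\Z$, for every $b$.

The homomorphisms are obtained from random combinations of Hecke translates of a single cohomology class. The main tool is a random diffeomorphism of $\R^{n-1}$ that moves discs into the region where a log-correlated Gaussian field is large. The number 13 comes from an explicit inequality in one variable.
\end{abstract}

\maketitle

\section*{Introduction}

The aim of this paper is the following result. Hyperbolic manifolds are always connected and of constant curvature $-1$.

\begin{teo} \label{main:teo}
Let $M$ be a closed arithmetic hyperbolic manifold of dimension $n\geq 13$. For every $b\geq 1$ there are a finite cover $M'\to M$ and a surjective homomorphism $\pi_1(M')\to\Z^b$ whose kernel is finitely presented.
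\end{teo}

Here is a first consequence.

\begin{cor}
Every such $M$ has finite covers of arbitrarily large degree whose fundamental groups have presentations with a bounded number of generators and relators. If $n$ is even, $\pi_1(M)$ contains a finitely presented subgroup with full limit set that is not of type ${\rm F}_{n/2}$.
\end{cor}
\begin{proof}
Write $\pi_1(M')=N\rtimes\Z$, where $N$ has $s$ generators and $s'$ relators. Each subgroup $N\rtimes k\Z$ has a presentation with $s+1$ generators and $s+s'$ relators. The limit set of $N$ is full because $N$ is an infinite normal subgroup of a lattice. If $n$ is even, then $b^{(2)}_{n/2}(M')\neq 0$, so $N$ is not of type ${\rm F}_{n/2}$ by the mapping torus theorem \cite{Lu}.
\end{proof}

It is conjectured that odd-dimensional hyperbolic manifolds of finite volume virtually fiber over the circle \cite{Ki2}. For closed manifolds of dimension at least 7, this amounts to finding a virtual map onto $\Z$ whose kernel is finitely presented and of type ${\rm FP}(\Z)$. Finite presentability is not detected by homology, and it is singled out as an open step in \cite[Section 1]{IMN} and \cite[Remark 1.4]{Ch}. Theorem \ref{main:teo} provides this step for closed arithmetic manifolds with $n\geq 13$. It can be combined with the known homological results.

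\begin{cor} \label{fields:cor}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $n\geq 13$, and let $\F$ be a field. Some finite-index subgroup of $\pi_1(M)$ maps onto $\Z$ with a finitely presented kernel that is of type ${\rm FP}(\F)$ if $n$ is odd, and of type ${\rm FP}_{n/2-1}(\F)$ if $n$ is even.
\end{cor}

We do not obtain type ${\rm FP}(\Z)$, so we do not obtain fibrations over the circle. Manifolds with cusps and the dimensions $5\leq n\leq 12$ are not treated.

\subsection*{Outline of the proof}
Lift a class in $H^1(M';\R)$ to a function $f\colon\Hy^n\to\R$. By a theorem of Renz, our task is to move the $2$-skeleton of a triangulation of $\Hy^n$ equivariantly so that $f$ increases at every point, and to do the same for $-f$.

We choose the class at random on a congruence cover of degree at most $e^{Ar}$, where $A$ is fixed and $r$ is large. On each ball of radius $r$, the function $f$ is then close to a Gaussian function $h$ that does not depend on $M$. It is enough to show that discs near the centre of one ball can be raised with respect to $h$, with probability of failure much smaller than $e^{-Ar}$.

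In the half-space model, $h$ is a sum of independent random functions on $\R^d$, where $d=n-1$, one for each scale. We compose small gradient descents along these functions, from the finest scale to the coarsest. The resulting diffeomorphism compresses the region where $h$ is low. If $d\geq 12$, the codimension-two skeleton of this region becomes so small that discs can avoid it.

\subsection*{Related work}
We describe the earlier results closest to ours, and the origin of the tools.

\subsubsection*{Finitely presented kernels}
Above dimension 3, the examples that we know in the literature of finite-volume hyperbolic manifolds whose group maps onto $\Z$ with finitely presented kernel have cusps and dimension between 5 and 8. They are due to Italiano, Martelli, and Migliorini \cite{IMM, IMM5, IM} and to Guo \cite{Gu}. In dimension 4 there are none, since $b_2^{(2)}\neq 0$. The constructions in \cite{IMM, IMM5, IM} use right-angled polytopes, the game of Jankiewicz -- Norin -- Wise \cite{JNW}, and the ascending and descending links of Bestvina -- Brady \cite{BB}. Proposition \ref{raise:prop} below is a large-scale substitute for the simple connectivity of such links.

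Word-hyperbolic groups of arbitrarily large dimension with finitely presented kernels were found by Llosa Isenrich and Py \cite{LP} among complex hyperbolic lattices, and by Italiano, Migliorini, and Ng \cite{IMN} inside right-angled Coxeter groups.

\subsubsection*{Homological methods}
For RFRS groups, Kielak \cite{Ki} and Fisher \cite{Fi} showed that $L^2$-Betti numbers govern the virtual existence of kernels that are finitely generated, or of type ${\rm FP}_k(\F)$. Chen \cite{Ch} recently computed these numbers over all fields for hyperbolic manifolds with virtually RFRS fundamental group. We need these theorems only for Corollary \ref{fields:cor}. Theorem \ref{main:teo} does not use the RFRS property, and it also covers the arithmetic manifolds defined by quaternionic forms.

\subsubsection*{Random fields and flows}
Ding, Gwynne, and Zhuang \cite{DGZ} proved that the thick points of the log-correlated Gaussian field contain paths in high dimension. We need a statement of this kind for discs. Our diffeomorphisms are discrete versions of the isotropic flows of Le Jan and Baxendale -- Harris \cite{LJ, BH}, driven by the field itself. The idea of killing homotopy groups with a random flow that is contracting on average is due to Elworthy and Rosenberg \cite{ER}. Random cohomology classes were used for Coxeter groups in \cite{JNW}. Translating a class by the commensurator is a classical way to produce cohomology, see for instance \cite{Ve}.

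\subsection*{Structure of the paper}
Section \ref{h:section} defines and studies the random function $h$; no lattice appears there. In Section \ref{f:section} we approximate $h$ by cohomology classes of congruence subgroups, and prove Theorem \ref{main:teo} and Corollary \ref{fields:cor}.

\section{The random function $h$} \label{h:section}
Throughout the paper $d=n-1\geq 12$. The letter $C$ denotes a constant that may change from line to line. It never depends on the large parameters $R$ and $r$ introduced below. We write $Y^i$ for the $i$-skeleton of a complex $Y$, and $\cH^i$ for the $i$-dimensional Hausdorff measure.

\subsection{White noise}
Let $g\colon\R^d\to\R$ be smooth, radial, and compactly supported, with $\|g\|_2=1$. It will be chosen in Lemma \ref{step:lemma}. Set $K=g*g$, so that $K(0)=1$. Let $\omega$ be a white noise on $\R^d\times\R$. For $s<t$ define
$$H_{s,t}(y)=\int_{\R^d\times[s,t]}e^{du/2}\,g\big(e^u(y-w)\big)\,\omega({\rm d}w,{\rm d}u).$$
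This is a smooth centred Gaussian function on $\R^d$, with covariance
$$\E\,H_{s,t}(y)H_{s,t}(y')=\int_s^tK\big(e^u(y-y')\big)\,{\rm d}u.$$
Non-overlapping intervals give independent functions, and $H_{s,t}(e^{-s}\,\cdot\,)$ has the law of $H_{0,t-s}$.

\subsection{A Lyapunov function}
We fix the constants
$$\sigma=\sqrt{2/d},\qquad\theta=\frac{6}{5\sigma},\qquad\delta=\frac1{100},\qquad\varepsilon=\frac{\delta}{4\theta}.$$
Given any smooth radial function $K$, write $k_2=-\partial_1^2K(0)$ and $k_4=\partial_1^2\partial_2^2K(0)$. For a linear subspace $E\subset\R^d$ of codimension $j$, consider the operator
$$\cL_{K,E}V=\frac{k_2\sigma^2}2\Delta V-z\cdot\nabla V+\sigma\theta\,\nabla K\cdot\nabla V+\Big(\sigma\theta\tr_E\nabla^2K+\frac{k_4\sigma^2}2j(d-j)+\frac{\theta^2}2\Big)V$$
on functions of $z\in\R^d$. Here $\tr_E$ is the trace of the restriction of a quadratic form to $E$. The following lemma is where the assumption $n\geq 13$ is needed.

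\begin{lemma} \label{V:lemma}
Let $K_0(z)=e^{-|z|^2/2}$. There is a smooth function $V\geq 1$ on $\R^d$, with $V(0)=1$ and $|\nabla^iV|\leq C(1+|z|)^{-i}V$ for $i\leq 3$, such that
$$\cL_{K_0,E}V\leq-\Big(2+\frac1{75}\Big)V$$
for every $E$ of codimension $j\leq 2$.
\end{lemma}
\begin{proof}
Choose a smooth concave function $\rho$ on $[0,\infty)$ that is the identity on $[0,5]$ and is eventually constant. Define $\phi$ by $\phi(0)=0$ and $\phi'(s)=\frac d6\,\rho(s)/s$. Then $0<\phi'\leq d/6$ and $\phi''\leq 0$, and $s\phi'\geq 5d/6$ for $s\geq 5$. Set $V(z)=e^{\phi(|z|^2)}$. Near infinity $V$ is a multiple of a power of $|z|$, and this gives the bounds on its derivatives.

Write $s=|z|^2$. Since $j\leq d/6$, we have
$$\frac{j(d-j)}d\leq\frac{5d}{36},\qquad\tr_E\nabla^2K_0\leq e^{-s/2}\Big(s-\frac{5d}6\Big).$$
Moreover $k_2=k_4=1$, $\theta^2/2=9d/25$, and
$$\frac{\Delta V}{d\,V}=2\phi'+\frac{4s}d\big(\phi''+\phi'^2\big)\leq\frac d3+\frac23s\phi'.$$
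Therefore $\cL_{K_0,E}V/V\leq G(s)+5d/36+9d/25$, where
$$G(s)=\frac d3-\frac43s\phi'-\frac65e^{-s/2}\Big(2s\phi'-s+\frac{5d}6\Big).$$

We claim that $G\leq-2d/3$. If $s\geq 5$, then $G\leq d/3-10d/9+\frac65se^{-s/2}$, and the last term is less than $1<d/9$. If $s\leq 5$, then $\phi'=d/6$ and $2\phi'-1\geq d/4$, so
$$G(s)\leq\frac d3-d\Big(\frac{2s}9+e^{-s/2}\Big(1+\frac{3s}{10}\Big)\Big).$$
The expression in the outer brackets equals 1 at $s=0$. Its derivative is
$$e^{-s/2}\Big(\frac29e^{s/2}-\frac15-\frac{3s}{20}\Big)\geq e^{-s/2}\,\frac{4-7s+5s^2}{180}>0,$$
where we used $e^{s/2}\geq 1+s/2+s^2/8$. This proves the claim. Finally,
\[\Big(-\frac23+\frac5{36}+\frac9{25}\Big)d=-\frac{151}{900}\,d\leq-\frac{151}{75}.\qedhere\]
\end{proof}

\subsection{Random diffeomorphisms}
Let $\tau\in(0,1)$ and $W=\tau^{-1/2}H_{0,\tau}$. The covariance of $W$ is the radial function $K_\tau(z)=\tau^{-1}\int_0^\tau K(e^uz)\,{\rm d}u$. As $\tau\to 0$, it tends to $K$ uniformly with all derivatives.

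Fix a smooth partition of unity of $\R^d$ made of the integer translates of one compactly supported function. Let $\zeta$ be the sum of those members on whose support $\|W\|_{C^2}\leq\tau^{-1/10}$. Define the random vector field
$$U=-\sigma\sqrt\tau\,\zeta\,\nabla W.$$
We always have $|U|+\|DU\|\leq C\tau^{2/5}$, with $C$ independent of $\tau$. We take $\tau$ so small that this is at most $1/2$. Then ${\rm id}+U$ is a diffeomorphism.

For a linear map $S$ of $\R^d$, let $J_E(S)$ be the factor by which $S$ multiplies volumes in the subspace $E$.

\begin{lemma} \label{step:lemma}
One can choose $g$ and $\tau$ so that, for all $x,y\in\R^d$ and all $E$ of codimension $j\leq 2$,
$$\E\Big[V\big(e^{-\tau}(x+U(x)-y)\big)\,J_E\big(I+DU(x)\big)\,e^{-\theta H_{0,\tau}(y)}\Big]\leq e^{-(2+\delta)\tau}\,V(x-y).$$
\end{lemma}
\begin{proof}
The function $K_0$ is the convolution square of a multiple of $e^{-|z|^2}$. Cutting this function off far from the origin and normalising, we get $g$ such that $K$ is as close to $K_0$ as we like in the uniform $C^4$ norm. The functions $\nabla V/V$ and $\Delta V/V$ are bounded. So by Lemma \ref{V:lemma} we can fix $g$ such that $\cL_{K_\tau,E}V\leq-(2+1/80)V$ for all small $\tau$. With $z=x-y$, it now suffices to show that the expectation equals
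\begin{equation} \label{taylor:eqn}
V(z)+\tau\,\cL_{K_\tau,E}V(z)+O(\tau^{6/5})\,V(z),
\end{equation}
uniformly in $x$, $y$, and $E$.

Write $U=U(x)$, $S=DU(x)$, and $H=H_{0,\tau}(y)=\sqrt\tau\,W(y)$. Let $S_1\colon E\to E$ and $S_2\colon E\to E^\perp$ be the components of $S|_E$. The bounds on the derivatives of $V$ and on $U$ give
\begin{align*}
V\big(e^{-\tau}(z+U)\big)&=V-\tau\,z\cdot\nabla V+\nabla V\cdot U+\tfrac12\nabla^2V(U,U)+O(\tau^{6/5})\,V,\\
J_E(I+S)&=1+\tr S_1+\tfrac12\big((\tr S_1)^2-\tr S_1^2\big)+\tfrac12\tr(S_2^TS_2)+O(\tau^{6/5}),\\
e^{-\theta H}&=1-\theta H+\tfrac12\theta^2H^2+O\big(|H|^3e^{\theta|H|}\big).
\end{align*}
On the right, $V$ and its derivatives are evaluated at $z$. In the product we keep the term $-\tau z\cdot\nabla V$ and the other terms of degree at most two in $(U,S,H)$ that do not contain it. The rest has expectation $O(\tau^{6/5})V$.

The $C^2$ norm of $W$ on a ball of fixed radius has all its moments bounded uniformly in $\tau$. So $\zeta=1$ near $x$, except with probability $O(\tau^{10})$. By the Cauchy--Schwarz inequality, we may replace $\zeta$ by 1 in the terms that we kept. Then $U$, $S$, $H$ are centred Gaussian variables, $U$ and $S$ are uncorrelated, and
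\begin{gather*}
\E\,U_aU_b=\tau\sigma^2k_2\,\delta_{ab},\qquad\E\,S_{ab}S_{ce}=\tau\sigma^2k_4\,(\delta_{ab}\delta_{ce}+\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc}),\\
\E\,H^2=\tau,\qquad\E\,HU=-\tau\sigma\nabla K_\tau(z),\qquad\E\,HS=-\tau\sigma\nabla^2K_\tau(z),
\end{gather*}
where $k_2$ and $k_4$ refer to $K_\tau$. In particular $(\tr S_1)^2-\tr S_1^2$ has mean zero, and $\tr(S_2^TS_2)$ has mean $\tau\sigma^2k_4\,j(d-j)$. Adding up the terms gives (\ref{taylor:eqn}).
\end{proof}

From now on $g$ and $\tau$ are fixed. Let $R=l\tau$ with $l$ a positive integer. For $0\leq i<l$, build $U_i$ from $H_{i\tau,(i+1)\tau}(e^{-i\tau}\,\cdot\,)$ exactly as $U$ was built from $H_{0,\tau}$. Set
$$\psi_i(x)=x+e^{-i\tau}U_i(e^{i\tau}x),\qquad\Psi=\psi_0\circ\psi_1\circ\cdots\circ\psi_{l-1}.$$
Summing a geometric series, we see that the diffeomorphism $\Psi$ moves every point by at most $C$. The restrictions of $\Psi$ and $H_{0,R}$ to a subset of $\R^d$ depend only on the noise over its $C$-neighbourhood.

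\begin{lemma} \label{Psi:lemma}
For every $y\in\R^d$ and every $E$ of codimension at most 2,
$$\E\big[J_E(D\Psi(y))\,e^{-\theta H_{0,R}(y)}\big]\leq e^{-(2+\delta)R}.$$
\end{lemma}
\begin{proof}
Let $\Psi_i=\psi_i\circ\cdots\circ\psi_{l-1}$, with $\Psi_l={\rm id}$, and set
$$Z_i=V\big(e^{(i-1)\tau}(\Psi_i(y)-y)\big)\,J_E\big(D\Psi_i(y)\big)\,e^{-\theta H_{i\tau,R}(y)}.$$
Condition on the noise over $u\geq(i+1)\tau$. This determines $\Psi_{i+1}$ and $Z_{i+1}$, and it is independent of $H_{i\tau,(i+1)\tau}$. Apply Lemma \ref{step:lemma} to the points $e^{i\tau}\Psi_{i+1}(y)$ and $e^{i\tau}y$, and to the subspace $D\Psi_{i+1}(y)E$. We get $\E Z_i\leq e^{-(2+\delta)\tau}\,\E Z_{i+1}$. The lemma follows because $Z_l=1$ and $V\geq 1$.
\end{proof}

\subsection{Discs in $\R^d$}
We need a simple topological fact.

\begin{lemma} \label{graph:lemma}
Let $\cB$ be a union of closed $d$-cubes of a cubical grid of $\R^d$. Let $c\colon D^2\to\R^d\setminus\cB^{d-2}$ be a map whose boundary misses $\cB$. Then $c|_{\partial D^2}$ extends to a map $D^2\to P\setminus\cB$, where $P$ is the union of the cubes that meet the image of $c$.
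\end{lemma}
\begin{proof}
In the barycentric subdivision of $P$, let $P_0$ be spanned by the barycentres of the faces not in $\cB$, and let $P_1$ be spanned by those of the faces not in $\cB^{d-2}$. These are deformation retracts of $P\setminus\cB$ and $P\setminus\cB^{d-2}$.

A simplex of $P_1$ that is not in $P_0$ is a chain of faces whose smallest member lies in $\cB$, and hence has dimension at least $d-1$. So $P_1$ is obtained from $P_0$ by adding vertices and edges. Therefore a loop of $P_0$ that is null-homotopic in $P_1$ is null-homotopic in $P_0$.
\end{proof}

\begin{prop} \label{flat:prop}
Fix $a>0$. If $R\in\tau\Z$ is large enough, the following holds with probability at least $1-e^{-aR}$. For every $j\leq 2$ and every map $c\colon D^j\to\R^d$ with $|c|\leq e^{aR}$, there is a map $c'\colon D^j\to\R^d$ with
$$|c'-c|\leq R^2,\qquad H_{0,R}\circ c'\geq\varepsilon R.$$
\end{prop}
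\begin{proof}
Write $H=H_{0,R}$. Let $Y$ be the cubical grid of mesh $e^{-R}$. Let $\cB$ be the union of the closed cubes of $Y$ that contain a point where $H<\varepsilon R$. We must move $c$ off $\cB$.

\emph{Defective cubes.} We call a closed unit cube $Q$ of the integer grid \emph{defective} if at least one of the following holds:
\begin{enumerate}
\item the oscillation of $H$ exceeds $\varepsilon R$ on some cube of $Y$ that meets $Q$;
\item $\cH^{d-j}\big(\Psi(Q\cap Y^{d-j}\cap\{H\leq 2\varepsilon R\})\big)>R^{-d}$ for some $j\in\{0,1,2\}$.
\end{enumerate}
The derivatives of $H(e^{-R}\,\cdot\,)$ of each positive order have variance bounded independently of $R$. So the oscillation of $H$ on a cube of $Y$ has a uniformly Gaussian tail, and (1) has probability at most $Ce^{dR}e^{-R^2/C}$.

We have $\cH^{d-j}(Q\cap Y^{d-j})\leq Ce^{2R}$. By the area formula and Lemma \ref{Psi:lemma}, the measure in (2) has expectation at most
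$$Ce^{2R}\,e^{2\theta\varepsilon R}\,e^{-(2+\delta)R}=Ce^{-\delta R/2}.$$
Hence $Q$ is defective with probability at most $e^{-\delta R/3}$ for large $R$.

Whether $Q$ is defective depends only on the noise over its $C$-neighbourhood. So among any $k$ unit cubes, at least $k/C$ give independent events. The probability that a given ball of radius $R^2$ meets $k$ defective cubes is therefore at most
$$(CR^{2d})^k\,e^{-\delta Rk/C}.$$
Fix $k$ large in terms of $a$. With probability at least $1-e^{-aR}$, every ball of radius $R^2$ centred at an integer point of norm at most $2e^{aR}$ meets fewer than $k$ defective cubes. We assume this from now on.

\emph{Moving a triangulation.} Dilate a fixed periodic triangulation of $\R^d$ by the factor $R$. Let $\cT$ be the finite subcomplex generated by the simplices that meet the ball $\{|y|\leq e^{aR}\}$. Move each vertex of $\cT$ by an independent vector, uniform in the ball of radius $R$, and extend affinely to a map $\iota\colon\cT^2\to\R^d$. We bound the probability that $\iota(\Delta)$ meets $\Psi(\cB^{d-j})$, for a simplex $\Delta$ of dimension $j\leq 2$.

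Only the $O(R^d)$ unit cubes within distance $CR$ of $\Delta$ matter. If $Q$ is not defective, then $H\leq 2\varepsilon R$ on $Q\cap\cB$. So the relevant part of $\Psi(\cB^{d-j})$ is covered by a rectifiable set $\mathcal S$ with $\cH^{d-j}(\mathcal S)\leq C$, together with $k$ balls of radius $C$.

Consider a possibly degenerate $j$-simplex of diameter at most $CR$. The translations that make it meet $\mathcal S$ have volume at most $CR^j\cH^{d-j}(\mathcal S)$, by the area formula. Those that make it meet one of the balls have volume at most $CkR^j$. Integrating first over the common translation of the $j+1$ vertices, we find that our probability is at most $C(1+k)R^{j-d}$.

This tends to zero as $R\to\infty$. The event for $\Delta$ is independent of the family of events for all the simplices disjoint from $\Delta$, and $\Delta$ meets a bounded number of simplices. By the Lov\'asz local lemma \cite[Chapter 5]{AS}, we can choose $\iota$ so that none of the events occurs.

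\emph{Conclusion.} The map $\Psi^{-1}\circ\iota$ sends the vertices of $\cT$ outside $\cB$. It sends the edges outside $\cB^{d-1}$, and hence outside $\cB$ by connectedness. It sends the triangles outside $\cB^{d-2}$. Applying Lemma \ref{graph:lemma} to each triangle, we get a map $\cT^2\to\R^d\setminus\cB$ that moves points by at most $CR$. Finally, we push $c$ into $\cT^2$, again moving points by at most $CR$, and compose with this map.
\end{proof}

\subsection{The function on $\Hy^n$}
In the half-space model, let $(y,t)\in\R^d\times\R$ denote the point at Euclidean height $e^{-t}$ above $y$. Set $o=(0,0)$. The points of the hyperbolic ball $B(o,r)$ satisfy $|t|\leq r$ and $|y|\leq e^r$.

\begin{lemma} \label{unique:lemma}
Let $\beta$ be a smooth harmonic map from $\Hy^n$ to a Hilbert space, such that $\|\beta(p)-\beta(p')\|^2=v(\dist(p,p'))$ for some function $v$. Then $v$ is determined up to a multiplicative constant, and $v(s)\leq Cs$.
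\end{lemma}
\begin{proof}
The Laplacian in $p$ of $\|\beta(p)-\beta(p')\|^2$ is $2\|D\beta(p)\|^2$. This does not depend on $p'$, and it is a function of $\dist(p,p')$, so it is constant. Hence $v'(s)$ is a multiple of the bounded function $(\sinh s)^{-d}\int_0^s(\sinh u)^d\,{\rm d}u$, and $v(0)=0$.
\end{proof}

Let $\nu_p$ be the visual probability measure of $p=(y,t)$ on $\R^d$. The density of $\nu_o$ is proportional to $(1+|y|^2)^{-d}$. Define two functions of $(w,u)\in\R^d\times\R$ by
$$\kappa_p=e^{du/2}\,1_{\{u<t\}}\,g\big(e^u(y-w)\big),\qquad\kappa'_p=e^{du/2}\int g\big(e^u(y'-w)\big)\,{\rm d}\nu_p(y').$$
For fixed $u$, the squared $L^2(\R^d)$ norm of $\kappa_o-\kappa'_o$ is $O(e^{-du})$ if $u>0$, by Young's inequality. It is $O(e^{2u})$ if $u<0$, because $\nu_o$ has finite first moment. So $\|\kappa_p-\kappa'_p\|_2$ is finite. It does not depend on $p$, by invariance under Euclidean translations and dilations.

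Set $\nu=\nu_p-\nu_{p'}$, a measure of total mass zero. For $z\neq 0$, the integral $\int_\R(K(e^uz)-1_{\{u<0\}})\,{\rm d}u$ equals $-\log|z|$ plus a constant. Therefore
$$\|\kappa'_p-\kappa'_{p'}\|_2^2=-\iint\log|y-y'|\,{\rm d}\nu(y)\,{\rm d}\nu(y').$$
A M\"obius transformation changes $\log|y-y'|$ by a function of $y$ plus a function of $y'$. So the right-hand side has the form $v(\dist(p,p'))$, and we keep the notation $v$ for this function. The Poisson kernel is harmonic in $p$, so Lemma \ref{unique:lemma} applies to $\beta(p)=\kappa'_p-\kappa'_o$.

We can now define the Gaussian functions
$$h(p)=\int(\kappa_p-\kappa_o)\,{\rm d}\omega,\qquad h'(p)=\int(\kappa'_p-\kappa'_o)\,{\rm d}\omega.$$
They satisfy $h(o)=h'(o)=0$ and
\begin{gather}
h(y,t)-h(y,s)=H_{s,t}(y), \label{increment:eqn}\\
\Var\big(h'(p)-h'(p')\big)=v(\dist(p,p')),\qquad\Var\big(h(p)-h'(p)\big)\leq C. \label{variance:eqn}
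\end{gather}
If $\dist(p,p')\leq 1$, the definition gives $\|\kappa_p-\kappa_{p'}\|_2^2\leq C\dist(p,p')$. So $h$ has a continuous version, and its oscillation on a unit ball has a uniformly Gaussian tail \cite[Theorems 1.3.3 and 2.1.1]{AT}.

By (\ref{variance:eqn}) and Lemma \ref{unique:lemma}, the variance of $h(p)-h(p')$ is at most $C(1+\dist(p,p'))$. A unit net of $B(o,r)$ has $O(e^{2dr})$ pairs of points. A union bound shows that for every $A>0$ there is $C_1\geq 1$ such that, for large $r$ and with probability at least $1-e^{-Ar}$,
\begin{equation} \label{modulus:eqn}
|h(p)-h(p')|\leq C_1\sqrt{r\,(1+\dist(p,p'))}\qquad\text{for all }p,p'\in B(o,r).
\end{equation}

\subsection{Discs in $\Hy^n$}
The next proposition is the goal of this section. It says that every disc near $o$ can be raised by a large amount, while none of its points descends much on the way.

\begin{prop} \label{raise:prop}
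For every $A>0$ there are $\eta>0$ and $0<\beta_0<\beta_1<\beta_2<\beta_3<1/2$ with the following property. For arbitrarily large $r$, with probability at least $1-2e^{-Ar}$, the estimate (\ref{modulus:eqn}) holds and every map $c\colon D^j\to B(o,2\beta_jr)$ with $j\leq 2$ admits a homotopy $c_s\colon D^j\to B(o,\beta_{j+1}r)$, $s\in[0,1]$, such that
$$c_0=c,\qquad h\circ c_s\geq h\circ c-\eta r,\qquad h\circ c_1\geq 10\eta r.$$
\end{prop}
\begin{proof}
Set $C_2=24+12(C_1+1)/\varepsilon$ and $\beta_{j+1}=C_2\sqrt{\beta_j}$, where $\beta_0$ is so small that $\beta_3<1/2$. Set $\eta=\sqrt{\beta_0}/10$. Choose an integer $L$ with $1/L\leq\beta_0$ and $4C_1/\sqrt L\leq\eta$. Let $r=LR$, where $R\in\tau\Z$ is large.

We assume (\ref{modulus:eqn}). In particular, $h$ changes by at most $\eta r/2$ between two points of $B(o,r)$ at distance at most $3R$. We also assume the conclusion of Proposition \ref{flat:prop}, with $a=(A+2)L$, for each of the functions $H_{iR,(i+1)R}(e^{-iR}\,\cdot\,)$ with $|i|\leq L$. The total probability of failure is at most $2e^{-Ar}$.

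Write $c(x)=(y(x),t(x))$ and $\rho=2\beta_jr$. We construct maps $y_i\colon D^j\to\R^d$ for $i_0\leq i\leq i_1$, where
$$i_0=-\lceil\rho/R\rceil,\qquad i_1=\lceil\rho/R\rceil+N,\qquad N=\big\lceil4(C_1+1)\sqrt{\beta_j}\,L/\varepsilon\big\rceil,$$
and we set $c^i=(y_i,\max\{t,iR\})$. We start with $y_{i_0}=y$, so that $c^{i_0}=c$.

Suppose that $c^i$ has been defined and takes values in $B(o,r)$. Then $|i|\leq L$ and $|e^{iR}y_i|\leq e^{aR}$. By our assumption there is a map $y'_i$ with
$$|y'_i-y_i|\leq R^2e^{-iR},\qquad H_{iR,(i+1)R}\circ y'_i\geq\varepsilon R.$$
Let $\lambda_i\colon D^j\to[0,1]$ be continuous, equal to 1 where $t\leq iR$ and to 0 where $t\geq(i+1)R$. Set $y_{i+1}=y_i+\lambda_i(y'_i-y_i)$.

The points $(y_i(x),iR)$ and $(y_{i+1}(x),iR)$ are at distance at most $5\log R$. There are three cases.
\begin{itemize}
\item If $t(x)\geq(i+1)R$, then $c^{i+1}(x)=c^i(x)$.
\item If $iR<t(x)<(i+1)R$, the point moves by at most $3R$, so $h$ drops by at most $\eta r/2$. For a given $x$, this happens for at most one $i$.
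\item If $t(x)\leq iR$, the point again moves by at most $3R$. By (\ref{increment:eqn}) and (\ref{modulus:eqn}), the value of $h$ increases by at least $\varepsilon R-C_1\sqrt{LR(1+5\log R)}\geq\varepsilon R/2$.
\end{itemize}

Join each $c^i$ to $c^{i+1}$ by the geodesic homotopy, and let $c_s$ be the concatenation. Its distance from $o$ is at most
$$\rho+3R(i_1-i_0)\leq 7\rho+9R+12(C_1+1)\sqrt{\beta_j}\,r/\varepsilon<\beta_{j+1}r.$$
In particular, the construction never leaves $B(o,r)$.

Along each geodesic segment, $h$ drops by at most $\eta r/2$ from its initial value. Together with the three cases above, this gives $h\circ c_s\geq h\circ c-\eta r$. Finally, $h\circ c\geq-2C_1\sqrt{\beta_j}\,r$ by (\ref{modulus:eqn}), and every $x$ is in the third case during the last $N$ steps. Hence
\[h\circ c_1\geq-2C_1\sqrt{\beta_j}\,r-\frac{\eta r}2+\frac{N\varepsilon R}2\geq\sqrt{\beta_j}\,r\geq 10\eta r.\qedhere\]
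\end{proof}

\section{The algebraic fibrations} \label{f:section}
We now construct cohomology classes that look like $h$ around every point of a finite cover of $M$.

\subsection{The invariant $\Sigma^2$}
Let $\Gamma$ be a torsion-free cocompact lattice of isometries of $\Hy^n$. A \emph{height function} for $\chi\in\Hom(\Gamma,\R)$ is a continuous $f\colon\Hy^n\to\R$ with $f(\gamma p)=f(p)+\chi(\gamma)$. A non-zero $\chi$ belongs to $\Sigma^2(\Gamma)$ if there is $C$ such that every map of $S^0$ or $S^1$ into $\{f\geq 0\}$ is null-homotopic in $\{f\geq-C\}$. This condition does not depend on $f$, and it passes to finite-index subgroups.

\begin{teo}[Renz \cite{Re}] \label{Renz:teo}
The set $\Sigma^2(\Gamma)$ is open in $\Hom(\Gamma,\R)$. A surjection $\Gamma\to\Z^b$ has finitely presented kernel if all the non-zero real characters that factor through it lie in $\Sigma^2(\Gamma)$.
\end{teo}

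We use the following criterion, which is standard in this theory \cite{BR, Re}.

\begin{lemma} \label{Sigma:lemma}
Let $X$ be a $\Gamma$-invariant triangulation of $\Hy^n$, and let $f$ be a height function for $\chi$. If there is a continuous equivariant map $\Phi\colon X^2\to X^2$ with $f\circ\Phi>f$, then $\chi\in\Sigma^2(\Gamma)$.
\end{lemma}
\begin{proof}
By cocompactness, $f\circ\Phi-f$ has a positive minimum. So $f$ is unbounded and $\chi\neq 0$. Again by cocompactness, $f\geq f(p)-C$ on the geodesic segment from $p$ to $\Phi(p)$.

Take a map of $S^0$ or $S^1$ into $\{f\geq 0\}$. Push it into $X^1$, losing a bounded height, and fill it with a disc $D$ in $X^2$. For large $k$ we have $f\geq 0$ on $\Phi^k(D)$. The geodesic homotopies from $\Phi^i(\partial D)$ to $\Phi^{i+1}(\partial D)$ lie in $\{f\geq-C\}$, with $C$ independent of $i$ and of the map. Together with $\Phi^k(D)$, they give the required null-homotopy.
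\end{proof}

\subsection{Congruence subgroups}
Let $M$ be as in Theorem \ref{main:teo}. There is a simply connected, almost $\Q$-simple group $\G\subset{\rm SL}_e$ over $\Q$ such that $\G(\R)$ is the product of ${\rm Spin}(n,1)$ and a compact group, and $\pi_1(M)$ is commensurable with the image of $\G(\Z)$ in the isometry group of $\Hy^n$. Let $\Gamma(\ell)$ be the principal congruence subgroup of level $\ell$. We need two known facts.

The first is that $\Gamma=\Gamma(\ell)$ has positive first Betti number for some $\ell\geq 3$. This holds whenever $n\neq 3,7$, by \cite{Mi, Li, LM, RV}. The group $\Gamma$ is torsion-free, so it acts freely on $\Hy^n$. By Hodge theory, there is a non-constant harmonic function $F\colon\Hy^n\to\R$ whose differential is $\Gamma$-invariant. In particular, $F$ is Lipschitz.

The second is the spectral gap for Hecke operators. There is a finitely supported probability measure $\mu$ on $\Gamma\backslash\G(\Q)$, invariant under right multiplication by $\Gamma$, such that the operator
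$$T\psi(x)=\sum_{\Gamma a}\mu(\Gamma a)\,\psi(ax)$$
has norm $\lambda<1$ on the functions of mean zero in $L^2(\Gamma\backslash\G(\R))$. See \cite{COU} for much sharper estimates. The weak form stated here follows from strong approximation and from property (T) for $\G(\Q_p)$, where $p$ is a prime at which $\G$ splits. One averages over a compact generating set of $\G(\Q_p)$ that contains the identity and is bi-invariant under the closure of $\Gamma$.

The power $T^m$ is defined by a measure $\mu_m$ of the same kind. Let $q$ be a common denominator of the entries of $a$ and $a^{-1}$, for all $\Gamma a$ in the support of $\mu$, and set $\Gamma_m=\Gamma(\ell q^{2m})$. Then
\begin{equation} \label{index:eqn}
[\Gamma:\Gamma_m]\leq q^{2me^2},\qquad a\Gamma_ma^{-1}\subset\Gamma\ \text{ whenever }\mu_m(\Gamma a)>0.
\end{equation}

\subsection{Random height functions}
Fix a $\Gamma$-invariant triangulation $X$ of $\Hy^n$ having $o$ as a vertex. Choose $r_0$ so that every simplex lies in $B(\gamma o,r_0)$ for some $\gamma\in\Gamma$.

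Let $\xi_{\Gamma a}$ be independent standard Gaussian variables. On the vertices of $X$ define
$$f(p)=\sum_{\Gamma a}\sqrt{\mu_m(\Gamma a)}\;\xi_{\Gamma a}\,\big(F(ap)-F(ao)\big),$$
and extend $f$ affinely to the simplices. The terms do not depend on the choice of the representatives $a$.

For $\gamma\in\Gamma$, the function $p\mapsto f(\gamma p)-f(\gamma o)$ is obtained from $f$ by permuting the variables $\xi_{\Gamma a}$. So it has the same law as $f$. If $\gamma\in\Gamma_m$, the permutation is trivial by (\ref{index:eqn}). Hence $f$ is a height function for a character of $\Gamma_m$.

For $p,p'\in\Hy^n$, consider the function $\psi_{p,p'}(x)=(F(xp)-F(xp'))^2$ on the compact space $\Gamma\backslash\G(\R)$. Its mean depends only on $\dist(p,p')$. The map that sends $p$ to the $L^2$ function $x\mapsto F(xp)-F(xo)$ is harmonic and non-constant. By Lemma \ref{unique:lemma}, we may rescale $F$ so that the mean of $\psi_{p,p'}$ is $v(\dist(p,p'))$.

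\begin{lemma} \label{coupling:lemma}
There is $C_3$ such that, if $r$ is large and $m=\lceil C_3r\rceil$, then $f$ and $h$ can be coupled as follows. At every vertex $p\in B(o,r)$, the difference $f(p)-h(p)$ is a sum of two centred Gaussian variables of variance at most $C$.
\end{lemma}
\begin{proof}
Let $p,p'\in B(o,r)$ be vertices and write $\psi=\psi_{p,p'}$. Then
$$\Var\big(f(p)-f(p')\big)=T^m\psi(1).$$
We have $|\psi|\leq Cr^2$, and $\psi$ is $Ce^{2r}$-Lipschitz for a fixed left-invariant metric on $\G(\R)$. So is $T^m\psi$, because $T$ commutes with right translations. Comparing $T^m\psi(1)$ with the average of $T^m\psi$ on a ball of small radius $\rho$, we get
$$\big|T^m\psi(1)-v(\dist(p,p'))\big|\leq Ce^{2r}\rho+Cr^2\lambda^m\rho^{-\dim\G/2}.$$
Take $\rho=e^{-(n+2)r}$ and $C_3$ large. Then the right-hand side is at most $Ce^{-nr}$.

Let $P$ and $P'$ be the covariance matrices of $f$ and $h'$ on the $O(e^{(n-1)r})$ vertices in $B(o,r)$. By (\ref{variance:eqn}) and polarisation, their entries differ by $O(e^{-nr})$. So $\|P-P'\|\leq 1$ in the operator norm when $r$ is large, and hence
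$$\|P^{1/2}-P'^{1/2}\|\leq\|P-P'\|^{1/2}\leq 1.$$
Realise the two Gaussian vectors as $P^{1/2}\xi$ and $P'^{1/2}\xi$, for one standard Gaussian vector $\xi$. Then sample the $\xi_{\Gamma a}$ and $\omega$ from their conditional laws. Now $f(p)-h'(p)$ is Gaussian with variance at most 1, and $h'(p)-h(p)$ is controlled by (\ref{variance:eqn}).
\end{proof}

From now on $m=\lceil C_3r\rceil$. By (\ref{index:eqn}), we can fix $A$ such that
$$[\Gamma:\Gamma_m]\leq e^{(A-1)r}$$
for all large $r$. Let $C_1$, $\eta$, and the $\beta_j$ be given by (\ref{modulus:eqn}) and Proposition \ref{raise:prop} for this $A$. We call a continuous function $f\colon\Hy^n\to\R$ \emph{good at} a point $p$ if:
\begin{enumerate}
\item[(a)] its oscillation on $B(p,r_0)$ is at most $\eta r/4$;
\item[(b)] $|f-f(p)|\leq C_1r$ on $B(p,r/2)$;
\item[(c)] for $j\leq 2$, every map $c\colon D^j\to B(p,2\beta_jr)$ admits a homotopy $c_s$ in $B(p,\beta_{j+1}r)$ with $c_0=c$, $f\circ c_s\geq f\circ c-2\eta r$, and $f\circ c_1\geq f(p)+9\eta r$.
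\end{enumerate}

\begin{cor} \label{good:cor}
For arbitrarily large $r$, the random function $f$ is good at $o$ with probability at least $1-3e^{-Ar}$.
\end{cor}
\begin{proof}
By Lemma \ref{coupling:lemma} and a union bound, $|f-h|\leq C\sqrt r$ at all the vertices in $B(o,r)$, except with probability $e^{-Ar}$. Suppose that this holds, together with the conclusions of Proposition \ref{raise:prop}. By (\ref{modulus:eqn}), we then have $|f-h|\leq C\sqrt r$ on the whole ball $B(o,r/2)$. For large $r$, conditions (a) and (b) follow from (\ref{modulus:eqn}), and (c) follows from the corresponding property of $h$.
\end{proof}

\subsection{Raising the $2$-skeleton}
We now assemble the local homotopies into an equivariant map.

\begin{lemma} \label{Phi:lemma}
Let $r$ be large, and let $f$ be a height function for a character of $\Gamma_m$ that is good at every point of $\Gamma o$. Then there is a continuous $\Gamma_m$-equivariant map $\Phi\colon X^2\to X^2$ with
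$$f(\Phi(x))\geq f(x)+\tfrac32\eta r,\qquad\dist(x,\Phi(x))\leq\beta_3r+4r_0.$$
\end{lemma}
\begin{proof}
For $j=0,1,2$ we construct an equivariant map $\Phi\colon X^j\to\Hy^n$ with
$$f(\Phi(x))\geq f(x)+(8-3j)\eta r,\qquad\dist(x,\Phi(x))\leq\beta_{j+1}r+r_0.$$
The group $\Gamma_m$ acts freely on the simplices, so it suffices to treat one $j$-simplex $\Delta$ in each orbit. Choose $p\in\Gamma o$ with $\Delta\subset B(p,r_0)$.

If $j=0$, apply (c) to the inclusion $c$ of $\Delta$, and set $\Phi=c_1$ on $\Delta$. Both inequalities hold by (a) and (c).

If $j>0$, the set $\Phi(\partial\Delta)$ lies in the convex ball $B(p,2\beta_jr)$. Extend $\Phi|_{\partial\Delta}$ to a map $c$ from $\Delta$ to this ball, and apply (c). Define $\Phi$ on a collar of $\partial\Delta$ by the homotopy $c_s|_{\partial\Delta}$, and on the rest of $\Delta$ by $c_1$. On the collar we have
$$f\circ\Phi\geq\min_\Delta f+\big(8-3(j-1)\big)\eta r-2\eta r=\min_\Delta f+(9-3j)\eta r.$$
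On the rest we have $f\circ\Phi\geq f(p)+9\eta r$. By (a), this completes the induction.

We have obtained $\Phi\colon X^2\to\Hy^n$ with $f\circ\Phi\geq f+2\eta r$. Working in the compact quotient, we now push $\Phi$ into the $2$-skeleton. Up to an arbitrarily small perturbation, each point moves inside one closed simplex. By (a), this costs less than $\eta r/2$ in height. It costs at most $3r_0$ in distance.
\end{proof}

\subsection{The finitely presented kernels}
We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main:teo}]
Let $f_1,\ldots,f_b$ be independent copies of the random function $f$, with characters $\chi_1,\ldots,\chi_b$ of $\Gamma_m$. For a unit vector $u\in\R^b$, set $f_u=\sum u_if_i$ and $\chi_u=\sum u_i\chi_i$. Each $f_u$ has the same law as $f$.

Let $\cN$ be a finite set of unit vectors that contains the coordinate vectors and is $\eta/(2C_1\sqrt b)$-dense in the sphere. It does not depend on $r$. Whether $f_u$ is good at $\gamma o$ depends only on the coset $\Gamma_m\gamma$, and the probability of this event does not depend on $\gamma\in\Gamma$. By Corollary \ref{good:cor}, the probability that some $f_u$ with $u\in\cN$ fails to be good at some point of $\Gamma o$ is at most
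$$|\cN|\cdot e^{(A-1)r}\cdot3e^{-Ar}.$$
This is less than 1 for a suitable large $r$. Fix $f_1,\ldots,f_b$ for which there is no failure.

Let $u'$ be any unit vector, and choose $u\in\cN$ with $|u-u'|\leq\eta/(2C_1\sqrt b)$. Let $\Phi$ be given by Lemma \ref{Phi:lemma} for $f_u$. Since $\beta_3<1/2$, the points $x$ and $\Phi(x)$ lie in a common ball $B(\gamma o,r/2)$. So (b) gives $|f_i(\Phi(x))-f_i(x)|\leq 2C_1r$ for every $i$. Hence
$$f_{u'}(\Phi(x))-f_{u'}(x)\geq\tfrac32\eta r-2C_1r\sqrt b\,|u-u'|>0.$$
By Lemma \ref{Sigma:lemma}, we have $\chi_{u'}\in\Sigma^2(\Gamma_m)$ for every unit vector $u'$.

The set $\Sigma^2(\Gamma_m)$ is open and the sphere is compact. So the same is true after replacing the $\chi_i$ with nearby rational characters. These are linearly independent, because $0\notin\Sigma^2(\Gamma_m)$. They define a surjection $\Gamma_m\to\Z^b$, whose kernel is finitely presented by Theorem \ref{Renz:teo}.

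Let $M'$ be the cover of $M$ with fundamental group $\Gamma_m\cap\pi_1(M)$. Restricting to this subgroup replaces both the image and the kernel with subgroups of finite index. This proves the theorem.
\end{proof}

\subsection{Homological finiteness}
We need the following form of the theorem of Kielak and Fisher \cite[Theorems 5.2 and 5.3]{Fi}. Let $G$ be a non-trivial RFRS group with a finite classifying space, whose $L^2$-Betti numbers over $\F$ vanish in degrees at most $k$. Then there are a finite-index subgroup $G'$ and an open set $\mathcal U=-\mathcal U$ in $\Hom(G',\R)$ whose closure contains $\Hom(G,\R)$, and whose non-zero elements lie in the homological invariant $\Sigma^k(G';\F)$. In particular, the kernel of a non-zero rational character in $\mathcal U$ is of type ${\rm FP}_k(\F)$, see \cite{BR, Fi}.

\begin{proof}[Proof of Corollary \ref{fields:cor}]
The proof of Theorem \ref{main:teo} gives a finite-index subgroup $G$ of $\pi_1(M)$ and a character $\chi$ with $\pm\chi\in\Sigma^2(G)$. Since $M$ is of simplest type, we may assume that $G$ is RFRS \cite{Ag, BHW}. By \cite[Theorem 1.1]{Ch}, the $L^2$-Betti numbers of $G$ over $\F$ vanish in all degrees different from $n/2$.

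Apply the statement above with $k=n$ if $n$ is odd, and with $k=n/2-1$ if $n$ is even. The open set $\Sigma^2(G')\cap-\Sigma^2(G')$ contains $\chi|_{G'}$, so it meets $\mathcal U$. The kernel of any rational character in the intersection is finitely presented and of type ${\rm FP}_k(\F)$. For odd $n$ it is of type ${\rm FP}(\F)$, because its cohomological dimension is at most $n$.
\end{proof}

\end{document}
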